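# Sharp large-time asymptotics for degenerate reaction–diffusion–convection equations in $\mathbb R^N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider compactly supported invading solutions of $u_t+\operatorname{div}f(u)=\operatorname{div}(D(u)\nabla u)+g(u)$ with $D(0)=0$. The dimension is arbitrary, the data have no symmetry, and for monostable $g$ the flux $f$ is arbitrary. In every direction in which the front outruns the drift $f'(0)$, we locate the free boundary up to $o(1)$. It is the boundary of a dilated convex body, corrected by an explicit direction-dependent multiple of $\log t$ and by a continuous shift. Behind it, the solution converges uniformly to the sharp travelling wave. For $f=0$ this proves the porous medium case of a conjecture of Du, Gárriz and Quirós.

## 1. Introduction

We study

$$\mathcal Nu:=u_t+\operatorname{div}f(u)-\operatorname{div}(D(u)\nabla u)-g(u)=0,\qquad x\in\mathbb R^N,\ t>0,\tag{1}$$

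with a bounded, compactly supported datum $u_0\ge0$. We assume:

- $f\in C^1([0,\infty);\mathbb R^N)\cap C^2(0,\infty)$.
- $D\in C[0,\infty)\cap C^2(0,\infty)$ is positive on $(0,\infty)$ and increasing near $0$, and $\int_0^1D(r)\,dr/r<\infty$. In particular $D(0)=0$.
- $g\in C^1[0,\infty)$, $g(0)=g(1)=0$ and $g'(1)<0$. For some $a\in[0,1)$ we have $g\le0$ on $[0,a]$, $g>0$ on $(a,1)$, and $g<0$ on $(1,\infty)$.
- Either **(I)** $a=0$, or **(II)** $a>0$, $f=0$ and $\int_0^1Dg>0$.

### Previous results

Corli and Malaguti [CM] study (1) in one dimension as a model of crowd motion. For a source with $g(0)>0$ they construct semi-wavefronts of every speed, and find a threshold speed beyond which the diffusive flux vanishes at the edge of the profile. When $g(0)=0$, so that empty regions persist, this threshold is the speed of the sharp wavefront; see [GK]. The basic question behind this ODE theory is whether its waves describe actual solutions.

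In one dimension, convergence to the sharp wave is known without convection [Bi, DQZ, Ga] and for Burgers-type convection [XJMY].

For $N\ge2$ the best results I know concern $f=0$ and power-law diffusion. They are due to Du, Quirós and Zhou [DQZ] for logistic $g$, and to Du, Gárriz and Quirós [DGQ] for general $g$ and doubly nonlinear diffusion. *Radial* solutions converge to the sharp wave placed at $c_*t-(N-1)c_\#\log t+\text{const}$. For nonradial solutions, the free boundary is located up to $O(1)$. In [DGQ, §2] it is conjectured that nonradial solutions converge to the wave with a Lipschitz angle-dependent shift, and that they need not become spherical.

For linear diffusion without convection, convergence with an angular shift is proved in [RRR, RR]. In anisotropic settings, Weinberger [W] gave an abstract first-order shape theorem, and Shabani [S] obtained the logarithmic term for the periodic semilinear KPP equation.

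### Results

Let $\mathcal Z$ be the set of $z\in C^1(0,1]$ such that $z/(r(1-r))$ lies between two positive constants. In the spirit of Hadeler and Rothe [HR], put

$$c(p)=\inf_{z\in\mathcal Z}\ \sup_{0<r<1}\Big(z'+f'\cdot p+|p|^2\frac{Dg}{z}\Big),\qquad p\in\mathbb R^N,$$

$$W=\{x:\ x\cdot p\le c(p)\ \text{for all }p\},\qquad \Sigma=\{n\in S^{N-1}:\ c(n)>f'(0)\cdot n\}.$$

Section 3 proves the following facts. The function $c$ is the support function of the convex body $W$, and $\Sigma\cup(-\Sigma)=S^{N-1}$. We have $\Sigma=S^{N-1}$ if $f=0$. We also have $\Sigma=S^{N-1}$ for *every* $f\in C^2[0,\infty)$ if $g'(0)>0$ and $D(r)/r^2\to\infty$ as $r\to0$.

For $p/|p|\in\Sigma$ there is a unique $z=z(\cdot,p)\in\mathcal Z$ with

$$z'+f'\cdot p+|p|^2Dg/z=c(p).\tag{2}$$

Set $Y(r,p)=\int_0^r|p|^2D/z$. Define $\Phi_p(\xi)=0$ for $\xi\ge0$, and $Y(\Phi_p(\xi),p)=-\xi$ for $\xi<0$. Then $\Phi_p(x\cdot p-c(p)t)$ is the sharp planar wave. Put

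$$V=\frac{|p|^2Dg}{z^2},\qquad \eta(r)=e^{-\int_0^rV},\qquad\langle\phi\rangle=\frac{\int_0^1\phi\,\eta}{\int_0^1\eta}.$$

With $\partial_v=v\cdot\nabla_p$, define

$$H(p)=\nabla^2c(p),\qquad B(p)(v,v)=\Big\langle D\,\Big|v-\frac{\partial_vz}{z}\,p\Big|^2\Big\rangle,\qquad\beta(p)=\operatorname{tr}(H^{-1}B).\tag{3}$$

Both forms annihilate $p$ and are positive definite on $\mathbb R^N/\mathbb Rp$, where the trace is taken. For $N=1$, $\beta=0$.

Say that $u$ *invades* if, for some $\ell>a$, the sets $\{u(\cdot,t)\ge\ell\}$, $t>0$, contain arbitrarily large balls. This is clearly necessary for the conclusions below.

**Theorem 1 (shape).** *Suppose $u$ invades. Then $u(\cdot,t)\to1$ uniformly on $tQ$ for every compact $Q\subset\operatorname{int}W$. For every open $O\supset W$, $\operatorname{supp}u(\cdot,t)\subset tO$ for large $t$. Invasion occurs if $u_0\ge\ell>a$ on a large enough ball. If $g'(0)>0$, it occurs for all $u_0\not\equiv0$.*

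Let $d(x,t)=\max_{|n|=1}(x\cdot n-c(n)t)$ be the signed distance to $\partial(tW)$, and let $n=n(x,t)$ be any maximizer.

**Theorem 2 (main result).** *Suppose $u$ invades. There is a continuous function $s:\Sigma\to\mathbb R$ such that the following holds, with*

$$\zeta=d(x,t)+\beta(n)\log t-s(n).$$

*Let $\Sigma'\subset\Sigma$ be compact and $\varepsilon>0$. For all large $t$ and all $x\in\mathbb R^N$ with $n(x,t)\in\Sigma'$,*

$$|u(x,t)-\Phi_n(\zeta)|\le\varepsilon,\qquad u(x,t)>0\ \text{ if }\zeta\le-\varepsilon,\qquad u(x,t)=0\ \text{ if }\zeta\ge\varepsilon.$$

**Corollary 3.** *Let $f=0$, let $\operatorname{supp}u_0\subset\overline B_R$, and suppose $u$ invades. Put $c_*=c(e_1)$, $\Phi=\Phi_{e_1}$ and $c_\#=\langle D\rangle/c_*$. Then*

$$\sup_{x\ne0}\big|u(x,t)-\Phi\big(|x|-c_*t+(N-1)c_\#\log t-s(x/|x|)\big)\big|\to0,$$

*and $|s(n)-s(n')|\le R|n-n'|$. For $N\ge2$ there are data whose free boundary approaches no family of spheres, whatever their centres.*

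This settles both conjectures of [DGQ] for $u_t=\Delta u^m+g(u)$, for all $m>1$ and all the monostable, combustion and bistable reactions considered there. Their gradient-dependent diffusions are not treated here. In directions outside $\Sigma$ we prove only Theorem 1.

**Example.** Take the traffic flux $f=u(1-u)\mathbf v$ with $\mathbf v\in\mathbb R^N$, together with $D=u$ and $g=u(1-u)$. For $|n|=1$, equation (2) is solved by $z=r(1-r)/(2c(n))$, and

$$c(n)=\tfrac12\Big(\mathbf v\cdot n+\sqrt{(\mathbf v\cdot n)^2+2}\Big),\qquad\beta(n)=\frac{N-1}{4c(n)}.$$

Here $W$ is an ellipsoid with foci $0$ and $\mathbf v$, and Theorem 2 applies to every nonzero datum in every direction.

Convection rules out radial comparison and reflection arguments, and the strong maximum principle fails at the free boundary. The proof instead uses three ingredients:

1. Barriers built with the density as an independent variable (§4).
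2. A Liouville theorem, based on the fact that the state $0$ is stable in the frame of a moving sharp front, even when $g'(0)>0$ (§6).
3. A viscous Hamilton–Jacobi equation for the shift, in which $t=\infty$ corresponds to a finite time (§7).

## 2. Comparison and compactness

Replacing $x$ by $x-f'(0)t$, we assume that $h:=f'$ satisfies $h(0)=0$. Let

$$A(r)=\int_0^rD,\qquad P(r)=\int_0^rD(s)\frac{ds}s,\qquad\rho_\nu(x)=e^{-\nu\sqrt{1+|x|^2}}.$$

All functions compared below take values in a fixed bounded interval, on which $g$ has Lipschitz constant $L$. Fix $\mu>0$ and $\delta_0\in(0,1/4)$ with $g'\le-2\mu$ on $[1-\delta_0,1+\delta_0]$.

We use DiBenedetto's theorem [Di], applied to $A(u)$: bounded weak solutions of (1) have an interior modulus of continuity depending only on the equation and the bound.

The usual weak (entropy) solution of the Cauchy problem is the limit of the positive classical solutions with data $u_0+1/j$. By a *solution* we mean a locally uniform limit of uniformly bounded positive classical solutions. Solutions are classical where positive. Translates $u(x_j+\cdot,t_j+\cdot)$ with $t_j\to\infty$ subconverge locally uniformly to entire solutions.

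Let $v\ge0$ be continuous, with $v_t$ and $\nabla^2v$ locally bounded in $\{v>0\}$. We call $v$ a *subsolution* if $\mathcal Nv\le0$ in $\{v>0\}$, and a *supersolution* if $\mathcal Nv\ge0$ in distributions. If $u$ is a solution, then $w=(v-u)_+$, respectively $w=(u-v)_+$, satisfies Kato's inequality

$$w_t+\operatorname{div}([f]w)\le\Delta([A]w)+[g]w,\qquad [\phi]:=\frac{\phi(u)-\phi(v)}{u-v}.\tag{4}$$

To see this, let $u$ first be positive and classical. Then (4) is the classical Kato inequality in $\{v>0\}$. Near $\{v=0\}$ it is immediate, because $u>v$ there. Finally, (4) passes to locally uniform limits.

Testing (4) with $\rho_1$ gives the comparison principle, and continuous dependence on bounded data in $L^1_{\rm loc}$. Extending $w$ by zero gives comparison in a space-time domain, provided the functions are ordered initially and near the lateral boundary.

**Lemma 4.**

(a) *The solution with datum $u_0$ is supported in $\{|x|\le C(1+t)\}$ and satisfies $u\le1+Ce^{-\mu t}$.*

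(b) *Given $R,\tau>0$ there is $\varepsilon>0$ such that, if a solution satisfies $u\le\varepsilon$ on $B_R\times[0,\tau]$ and $u(\cdot,0)=0$ on $B_R$, then $u=0$ on $B_{R/2}\times[0,\tau]$.*

(c) *If $u(x_0,t_0)>0$, then $u(x_0,t)>0$ for all $t\ge t_0$.*

(d) *If $|u-1|\le\delta_0$ on $B_R\times[-R,0]$, then $|u(0,0)-1|\le Ce^{-\nu R}$, with $C,\nu>0$ independent of $R$.*

*Proof.* The pressure $\mathsf p=P(v)$ transforms the equation into

$$\mathsf p_t=D(v)\Delta\mathsf p+|\nabla\mathsf p|^2-h(v)\cdot\nabla\mathsf p+D(v)g(v)/v.$$

For Lipschitz $\mathsf p$, the flux $v\nabla\mathsf p$ vanishes at the free boundary. Values of $v$ above $\sup u$ play no role in (4).

For (a), use the supersolutions $\mathsf p=(C+Ct-x\cdot n)_+$ and the ODE $\dot v=g(v)$.

For (b), use $\mathsf p=\frac\alpha2(|x|-\frac34R+\alpha t)_+$ with $\alpha=R/(4\tau)$. It is a supersolution where $v$ is small, since $D(0)=h(0)=0$.

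For (c), let $(x_0,t_0)=(0,0)$ and let $R$ be small. For every $\alpha>0$, the function $\varepsilon e^{-Lt}(R^2-\alpha t-|x|^2)_+$ is a subsolution if $\varepsilon$ is small. Here we use $D'\ge0$ near $0$.

For (d), $w=A(u)-A(1)$ solves $w_t=D\Delta w-h\cdot\nabla w-\kappa w$, with $\kappa$ bounded below by a positive constant. Compare $\pm w$ with $Ce^{-\nu R}(e^{-\nu t}+1/\rho_\nu)$ for small $\nu$. ∎

## 3. Planar waves

Let $X=\{z\in C^1[0,1]:z(0)=z(1)=0\}$. Fix $p\ne0$ and put $\gamma=|p|^2Dg$. Waves of speed $\sigma$ correspond to orbits of

$$\dot r=-z,\qquad\dot z=\gamma-(\sigma-h\cdot p)z.\tag{5}$$

The point $(1,0)$ is a saddle. Its unstable branch in $\{z>0\}$ is a graph $z_\sigma(r)$, depending continuously on $\sigma$, with

$$z_\sigma'=\sigma-h\cdot p-\gamma/z_\sigma,\qquad z_\sigma'(1)<0.$$

Continued to the left, it cannot vanish where $\gamma>0$. The function $z_\sigma^2$ is Lipschitz, locally uniformly in $\sigma$. Let $\mathcal S$ be the open set of those $\sigma$ for which $z_\sigma>0$ on $[0,1)$. These orbits are semi-wavefronts, as in [CM].

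**Proposition 5.** *The function $c$ is nonnegative, convex and $1$-homogeneous. For $p\neq0$, we have $c(p)+c(-p)>0$ and $\sup\mathcal S=c(p)$. On $\{c>0\}$, equation (2) has a unique solution in $\mathcal Z$, and the map $p\mapsto(c,z)\in\mathbb R\times X$ is smooth. There $H$ and $B$ are positive definite on $\mathbb R^N/\mathbb Rp$.*

*Proof.* Homogeneity is clear, and $c\ge0$ follows by considering $r\to0$. In case (I), $c$ is convex because $|p|^2/z$ is jointly convex in $(p,z)$. If $f=0$, then $c=c_*|p|$.

*Existence.* We first show:

$$\text{if $z_\sigma>0$ on $(0,1)$ and }\liminf_{r\to0}z_\sigma/r>0,\text{ then }\sigma\le c(p).\tag{6}$$

Otherwise some $w\in\mathcal Z$ has $w'+h\cdot p+\gamma/w<\sigma$. Then

$$(w-z_\sigma)\exp\Big(-\int_0^r\frac{\gamma}{wz_\sigma}\Big)$$

is strictly decreasing, is $\le0$ at $r=0$, and vanishes at $r=1$. This is impossible. Hence (6) holds, and $\mathcal S\subset(-\infty,c)$.

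In case (I), if $z_\sigma(0)=0$, the test functions $z_\sigma+\varepsilon r(1-r)\in\mathcal Z$ show that $\sigma\ge c$. So $\mathcal S=(-\infty,c)$ and $z_c(0)=0$. Suppose $c>0$ and $c/2<\sigma<c$. Then $z_\sigma\ge cr/4$ on an interval $[0,r_0]$ independent of $\sigma$, because at a first contact we would have $z_\sigma'>c/4$. The bound passes to $z_c$.

In case (II), $z_0^2=2\int_r^1\gamma$, so $0\in\mathcal S$. Let $\sigma_*>0$ be the right endpoint of the component of $\mathcal S$ containing $0$. For $0\le\sigma<\sigma_*$ we have $z_\sigma'\ge\sigma$, hence $z_\sigma\ge\sigma r$, on $[0,a]$. In the limit, $z_{\sigma_*}$ is positive on $(0,1)$, vanishes at $0$, and is at least $\sigma_*r$ on $[0,a]$.

In both cases $\gamma/z\to0$ at $0$, so the solution found lies in $\mathcal Z\cap X$. Any solution in $\mathcal Z$, of any speed, is an unstable branch. By (6) and the definition of $c$, its speed is $c(p)$. This gives uniqueness, and in case (II) it gives $c=\sigma_*>0$.

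Suppose, in case (I), that $c(p)+c(-p)=0$. The sum of the two functions $z_c$ belonging to $p$ and $-p$ would be positive, vanish at $0$, and have negative derivative. This is absurd. (The same computation excludes the case $c_1^*=-c_2^*$ left open in [CM, §8].)

Likewise, suppose $f\in C^2[0,\infty)$, $g'(0)>0$ and $c(p)=0$. Then $z_0\le Cr^2$, so $z_0'\le Cr-D/(Cr)$ near $0$. This is impossible if $D/r^2\to\infty$. The assertions about $\Sigma$ in §1 follow.

*Smoothness.* The left side of (2) is a smooth map of $(z,p)\in(\mathcal Z\cap X)\times\mathbb R^N$ into $C[0,1]$. Its derivative in $z$ is $\mathcal L=\partial_r-V$. Near $0$ we have $|V|\le CD/r$, and $(1-r)V$ has a positive limit at $1$.

For $w\in X$ we have $\langle\mathcal Lw\rangle=0$. Conversely, if $\phi\in C[0,1]$ and $\langle\phi\rangle=0$, the unique solution in $X$ of $\mathcal Lw=\phi$ is

$$w=\eta^{-1}\int_0^r\eta\phi=-\eta^{-1}\int_r^1\eta\phi.\tag{7}$$

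Indeed, l'Hôpital's rule shows that $w/(1-r)$, and hence $w'$, has a limit at $1$. So $(w,\sigma)\mapsto\mathcal Lw-\sigma$ is an isomorphism from $X\times\mathbb R$ to $C[0,1]$, and the implicit function theorem applies.

*The two forms.* Differentiating (2) once gives

$$\mathcal L\partial_vz+h\cdot v+Vb=\partial_vc,\qquad b:=2z\,p\cdot v/|p|^2.\tag{8}$$

Differentiating again and averaging gives

$$H(v,v)=2\Big\langle\frac{Dg}z\Big|v-\frac{\partial_vz}zp\Big|^2\Big\rangle.$$

The vector $v-p\,\partial_vz/z$ vanishes for $v=p$, by homogeneity. For $v\perp p$ it has length at least $|v|$. This proves the claim for $B$, and for $H$ in case (I). In case (II), use $c=c_*|p|$. ∎

Note that $\beta$ is $1$-homogeneous and that $\Phi_{\lambda p}(\lambda\xi)=\Phi_p(\xi)$ for $\lambda>0$. Also $1-\Phi_p(\xi)\le Ce^{\nu\xi}$ for some $\nu>0$, locally uniformly in $p$.

## 4. Curved barriers

For a smooth function $\xi(x,t)$ put

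$$E=\xi_t+c(\nabla\xi),\qquad\mathcal E\xi=E-B(\nabla\xi):\nabla^2\xi.$$

Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,\frac14]$ and $\chi=1$ on $[\frac12,\infty)$.

**Proposition 6.** *Let $\mathcal K\subset\{c>0\}$ be compact. There are $K,q_0>0$ with the following property. Let $q=q(t)\in(0,q_0]$ satisfy $|q'|\le\mu q$, and suppose that on an open set*

$$\nabla\xi\in\mathcal K,\quad|E|\le1,\quad|\nabla^2\xi|^2+|\nabla^3\xi|+|\nabla^4\xi|+|\nabla E|+|\nabla^2E|\le q.\tag{9}$$

*Then there is a function $U=U[\xi]$ such that:*

(i) *$\Phi_{\nabla\xi}(\xi/2)\le U\le\Phi_{\nabla\xi}(2\xi)$, and $U-\Phi_{\nabla\xi}(\xi)\to0$ uniformly as $\nabla^2\xi\to0$;*

(ii) *$U+q\chi(U)$ is a supersolution if $\mathcal E\xi\le-Kq$, and $U-q\chi(U)$ is a subsolution if $\mathcal E\xi\ge Kq$.*

*Proof.* **Level-set form.** Suppose $U$ is defined by $F(x,t,U)=0$, where $F=F(x,t,r)$ has $F_r>0$. The chain rule gives $\mathcal NU=-\mathcal R/F_r$ at $r=U$, where

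$$\mathcal R=F_t+h\cdot\nabla F+gF_r+\partial_r\Big(\frac{D|\nabla F|^2}{F_r}\Big)-D\Delta F.\tag{10}$$

Let $\Lambda=1+|\log(1-r)|$. Consider functions of $r\in(0,1)$ and of finitely many parameters. Call such a function *tame* if it is smooth in the parameters, and each parameter derivative is continuous and bounded by a constant times a power of $\Lambda$, locally uniformly in the parameters. Sums and products of tame functions are tame. By Proposition 5, the following are tame:

$$z',\qquad \big(z/(r(1-r))\big)^{\pm1},\qquad r(1-r)V,\qquad Y,\qquad r(1-r)Y_r.$$

**The corrector.** For a symmetric matrix $M$ define the tame function

$$J=(h-\nabla c)\cdot M\nabla_pY+\partial_r\Big(\frac{2z}{|p|^2}\,p\cdot M\nabla_pY\Big)-D\operatorname{tr}M.$$

We claim that

$$\langle J\rangle=-B:M.\tag{11}$$

By linearity take $M=v\otimes v$, and write a dot for $\partial_v$. By (8), $h\cdot v-\dot c+b'=\mathcal L(b-\dot z)$, so

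$$J=\dot Y\mathcal L(b-\dot z)+b\dot Y_r-D|v|^2.$$

Also $\dot Y_r=|p|^2D(b-\dot z)/z^2$. Integrating by parts, with no boundary terms,

$$\langle J\rangle=\langle\dot z\dot Y_r-D|v|^2\rangle=-\Big\langle D\Big(|v|^2-2\,p\cdot v\,\frac{\dot z}z+|p|^2\frac{\dot z^2}{z^2}\Big)\Big\rangle.$$

This is (11).

Let $w$ be given by (7) with $\phi=J-\langle J\rangle$. Define the symmetric matrix $\Gamma(r,p)$ by $z\,\Gamma:M=w$.

Near $0$, the $p$-derivatives of $\eta^{\pm1}$ are bounded, because $D/r$ is integrable. For $r\le r'$ near $1$, we have $\eta(r')/\eta(r)\le1$, and the $j$-th $p$-derivatives of this ratio are $O(\Lambda(r')^j)$. Moreover $\int_r^1\Lambda^j\le C_j(1-r)\Lambda(r)^j$. The two formulas in (7) therefore show that $\Gamma$ is tame. Since $w'=Vw+\phi$, so is $r(1-r)\Gamma_r$.

**The ansatz.** Fix a smooth $\Theta:\mathbb R\to[\frac12,2]$, constant outside a compact set, with $\Theta(s)=1+s$ near $0$. Put

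$$Z(r,p,M)=\int_0^rY_r\,\Theta(\Gamma:M)\,dr',\qquad F=\xi+Z(r,\nabla\xi,\nabla^2\xi).$$

Define $U$ by $F(x,t,U)=0$ where $\xi<0$, and $U=0$ elsewhere. We have $Y/2\le Z\le2Y$, and $Z\to Y$ locally uniformly on $[0,1)$ as $M\to0$. This gives (i).

Write $p=\nabla\xi$ and $M=\nabla^2\xi$. We have

$$\nabla\xi_t=\nabla E-M\nabla c,\qquad M_t=\nabla^2E-MHM-\nabla^3\xi\cdot\nabla c,$$

$$gF_r=Vz\Theta,\qquad\frac{D|\nabla F|^2}{F_r}=\frac{z|\nabla F|^2}{|p|^2\Theta}.$$

Hence $\mathcal R-E$ is a tame function of $r$ and of the parameters $p,M,\nabla^3\xi,\nabla^4\xi,\nabla E,\nabla^2E$. By (2), it vanishes when all parameters other than $p$ vanish. Its linear part in $M$ at that point is

$$J-\mathcal L(z\,\Gamma:M)=\langle J\rangle=-B:M.$$

Taylor's formula and (9) give, for a fixed power $j$,

$$|\mathcal R-\mathcal E\xi|\le Cq\Lambda^j.\tag{12}$$

**The vertical shift.** This step follows Fife and McLeod [FM]. Let $v=U\pm q\chi(U)$ and $r=U$. Under the respective hypothesis in (ii), estimate (12) gives

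$$\pm\mathcal NU\ge q(K-C\Lambda^j)/F_r.$$

For large $K$ this settles the region $0<r\le1/4$, where $v=U$.

For $r\ge1/4$, the quantity $1/F_r$ is comparable to $1-r$. Implicit differentiation gives $|U_t|+|\nabla U|+|\nabla^2U|\le C(1-r)\Lambda^j$, after increasing $j$. Therefore

$$\pm\mathcal Nv\ge q(1-r)\big(K/C-C\Lambda^j\big)+q'\chi(U)\mp\big(g(v)-g(U)\big),$$

with $C$ independent of $K$. For $r$ near $1$ and $q_0$ small, the last two terms sum to at least $\mu q$, while $C(1-r)\Lambda^j\le\mu$. On the remaining compact range of $r$, those two terms are $O(q)$, and we take $K$ large. So $\pm\mathcal Nv\ge0$ in $\{v>0\}$.

Finally, $U$ and $\nabla A(U)=-z\nabla F/(|p|^2\Theta)$ tend to $0$ at the smooth hypersurface $\{\xi=0\}$. Integration by parts produces no boundary term there, so the inequality holds in distributions. ∎

## 5. Proof of Theorem 1

**Upper bound.** Let $|n|=1$ and $\sigma>c(n)$. Choose $z\in\mathcal Z$ with $z'+h\cdot n+Dg/z\le\sigma$. For

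$$F=x\cdot n-\sigma t-k(t)+\int_0^rD/z,$$

formula (10) gives $\mathcal R\le-k'$. Take $q=q_0e^{-\mu(t-T)}$ and $k'=Kq$. For suitable $K$ and $q_0$, the last step of §4 makes $U+q\chi(U)$ a supersolution. By Lemma 4(a), it lies above $u$ at time $T$ if first $T$ and then $k(T)$ are large. Thus

$$u=0\quad\text{for }x\cdot n\ge\sigma t+C.\tag{13}$$

Finitely many such bounds give the assertion on the support. For $n\in\Sigma$, Proposition 6 with $\xi=x\cdot n-c(n)t-k(t)$ gives (13) with $\sigma=c(n)$, and with $C$ locally uniform in $n$.

**Lower bound.** We adapt arguments of [AW, W]. Let $\ell\in(a,1)$. Let $Q\subset\operatorname{int}W$ be the sum of a compact convex set and a closed ball, and let $k<c$ be its support function. Let $\phi_n(x\cdot n,t)$ be the solution with datum $\ell\,1_{\{x\cdot n<0\}}$. It is nonincreasing in its first argument, and $\phi_n(-\infty,t)\to1$ as $t\to\infty$.

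Choose $\sigma\in\mathcal S$ with $\sigma>k(n)$. For $\ell'\in(\ell,1)$ close to $1$, the orbit of (5) from $(\ell',0)$ follows the unstable branch and reaches $r=0$ with $z>0$. Extend the corresponding profile by $\ell'$ on the left and by $0$ on the right. This is a subsolution of speed $\sigma$, and at some time a translate of it lies below $\phi_n$. Hence

$$\phi_n(k(n)t,t)>\ell\tag{14}$$

for all $t$ beyond some $t_n$.

By comparison, the set of times satisfying (14) is closed under addition. By continuous dependence, it contains $[t_n,2t_n]$ for all directions near $n$. By compactness, (14) holds for all $n$ and all $t\ge\tau$, with a single $\tau$.

We claim that for $R\ge R_0$ and $t\in[\tau,2\tau]$, the solution with datum $\ell\,1_{RQ}$ is at least $\ell$ on $(R+t)Q$. Suppose this fails at points $(R_j+t_j)x_j$, with $R_j\to\infty$, $t_j\to t$ and $Q\ni x_j\to x$. The set $R_j(Q-x_j)$ contains a ball which contains the origin and whose radius tends to infinity. Along a subsequence, these balls converge to a set containing a half-space $\{x'\cdot n<0\}$. In the limit we get $\phi_n(t\,x\cdot n,t)\le\ell$, contradicting (14).

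By iteration, the claim holds for all $t\ge\tau$. So if $u\ge\ell$ on a large enough ball at some time, then $u\ge\ell$ on $tQ'$ for large $t$, for every compact $Q'\subset\operatorname{int}Q$. Limits of translates centred in $t_jQ'$ are then entire solutions with values in $[\ell,1]$. They equal $1$, by comparison with the ODE. This proves the lower bound and the first invasion criterion.

**The case $g'(0)>0$.** We may assume $u_0\le1$. The mass $I=\int u$ satisfies $0<I\le C(1+t)^N$ and $I'=\int g(u)$. Hence $\int g(u)=o(I)$ along some sequence $t_j\to\infty$. Since $g(r)\ge r/C$ on $[0,\frac12]$, the set $\{u>\frac12\}$ has measure at least $I/2$ at these times, for large $j$.

Tile $\mathbb R^N$ by cubes of any fixed side $R$. At least $I/(2R^N)$ of them meet $\{u>\frac12\}$, so on one of these $\int g(u)=o(1)$. By equicontinuity, $u(\cdot,t_j)\to1$ uniformly on the cubes so chosen. Thus $u$ invades. ∎

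## 6. A Liouville theorem

**Proposition 7.** *Let $c=c(p)>0$ and $\xi=x\cdot p-ct$. Let $0\le u\le1$ be an entire solution that vanishes for $\xi\ge C$ and tends uniformly to $1$ as $\xi\to-\infty$. Then $u=\Phi_p(\xi-s_0)$ for some constant $s_0$.*

*Proof.* We may assume $|p|=1$. We use sliding, as in Berestycki and Hamel [BH]. Steps 1 and 2 replace the strong maximum principle at the free boundary.

*Step 1: each set $\{u(\cdot,t_0)>0\}$ is connected.* One component contains a half-space $\{\xi<-C'\}$. Suppose $O$ is another component. By Lemma 4(c), $u=0$ on $\partial O\times(-\infty,t_0]$. Since $c>0$, also $u(\cdot,t_1)=0$ on $O$ for some $t_1<t_0$. Comparison with $\varepsilon e^{L(t-t_1)}$, for $\varepsilon\to0$, gives $u=0$ on $O\times[t_1,t_0]$. This is a contradiction.

*Step 2: there is $\delta\in(0,\delta_0)$ such that, if $v$ is a translate of $u$ and $u\le v$ on the set $\{u>\delta,\ v<1-\delta\}$, then $u\le v$ everywhere.* The function $w=(u-v)_+$ vanishes on $\{\delta<u<1-\delta\}$. So $w_0=w1_{\{u\le\delta\}}$ and $w_1=w1_{\{u\ge1-\delta\}}$ each satisfy (4).

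Test the inequality for $w_0$ with

$$\varphi=e^{\alpha\xi}\rho_1\big(x-(x\cdot p)p\big),\qquad \alpha=(L+2)/c.$$

The integral $I=\int w_0\varphi$ is bounded uniformly in $t\in\mathbb R$. For small $\delta$,

$$I'\le\Big(-c\alpha+L+C_\alpha\max_{[0,\delta]}(D+|h|)\Big)I\le-I.$$

Hence $I\equiv0$.

Where $w_1>0$ we have $[g]\le-2\mu$. Testing with $\rho_\nu$, for small $\nu$, gives $w_1\equiv0$ in the same way.

*Step 3: sliding.* Fix $(x_*,t_*)$ with $x_*\cdot p=ct_*$, and put

$$u^\lambda(x,t)=u(x+x_*-\lambda p,\,t+t_*).$$

By Step 2, $u^\lambda\ge u$ for large $\lambda$. Let $\lambda_*\ge0$ be minimal such that this holds for all $\lambda\ge\lambda_*$.

Suppose $\lambda_*>0$. By Step 2 there are $\lambda_j\uparrow\lambda_*$ and points at which $u>u^{\lambda_j}$, $u>\delta$ and $u^{\lambda_j}<1-\delta$. At these points $\xi$ is bounded. Translate them to the origin and pass to the limit. We obtain a solution $\tilde u$ satisfying the hypotheses of the proposition, with $\tilde u\le\tilde u^{\lambda_*}$ everywhere and $\tilde u=\tilde u^{\lambda_*}>0$ at the origin.

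By Step 1, every point of $\{\tilde u>0,\ t\le0\}$ is reached from the origin by a path in $\{\tilde u>0\}$ along which time does not increase. The classical strong maximum principle gives $\tilde u=\tilde u^{\lambda_*}$ on that set.

Start from a point where $\tilde u=\frac12$ and $t\le-j|t_*|$, and apply this identity $j$ times. We find a point where $\tilde u=\frac12$ and $\xi\le C-j\lambda_*$. This is impossible for large $j$.

So $\lambda_*=0$ for every $(x_*,t_*)$, and $u$ is a nonincreasing function of $\xi$ alone. Its orbit in (5) is the unstable branch with $\sigma=c$. Hence $u$ is a translate of $\Phi_p$. ∎

## 7. Proof of Theorem 2

The statement is local in $n$, so we work near a direction of $\Sigma$, taken to be $e_N$. Write $x=(y,x_N)$ and $\omega=y/t$. For $N=1$ the variables $y,\omega$ are absent, and the function $\Pi$ below is $0$.

By Proposition 5, near $\nabla c(e_N)$ the boundary of $W$ is a smooth graph $x_N=G(\omega)$ over a small ball $\Omega$. With $p=p(\omega)=(-\nabla G,1)$, we have $c(p)>0$ and

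$$\nabla c(p)=(\omega,G(\omega)).$$

Let $\hat H(\omega)$ and $\hat B(\omega)$ be the restrictions of $H(p)$ and $B(p)$ to $\mathbb R^{N-1}$. They are positive definite. Differentiating the last identity gives $-\nabla^2G=\hat H^{-1}$. Also $\beta=\beta(p)=\hat B:\hat H^{-1}$.

Choose $\delta>0$ such that $(\omega,G(\omega)-\delta')\in\operatorname{int}W$ for $\omega\in\overline\Omega$ and $0<\delta'\le2\delta$. Put

$$\xi^0=x_N-tG(\omega)=x\cdot p-c(p)t,\qquad\xi^1=\xi^0+\beta\log t.$$

Then $\nabla\xi^0=p$, $\xi^0_t=-c(p)$ and $\nabla_y^2\xi^0=\hat H^{-1}/t$. For $\xi=\xi^0+\varphi(y,t)$ it follows that

$$E=\dot\varphi+\big[c(p+\nabla\varphi)-c(p)-\nabla c(p)\cdot\nabla\varphi\big].\tag{15}$$

Here $\dot\varphi=\varphi_t+\omega\cdot\nabla_y\varphi$ is the time derivative at fixed $\omega$. The bracket is nonnegative, by convexity.

Take balls $\Omega_0\Subset\Omega_1\Subset\Omega$ and a smooth $\Pi(\omega)\in[0,1]$, equal to $0$ on $\Omega_0$ and to $1$ near $\partial\Omega_1$. We use comparison in

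$$\mathcal O=\{t>T,\ \omega\in\Omega_1,\ \xi^0>-\delta t\}.$$

The conclusions of Steps 1–5 concern large $t$ and the region $\xi^0\ge-\delta t$. Since $\Omega_0$ is arbitrary, a conclusion proved over $\Omega_0$ may afterwards be used over any compact subset of $\Omega$.

### Step 1. Location up to $O(\log t)$

We show that

$$u=0\ \text{ if }\xi^0\ge C,\qquad|u-1|\le t^{-2}\ \text{ if }\xi^0\le-C\log t.\tag{16}$$

The first part is (13). For the second, take $\kappa\in(0,\delta/2)$ small and

$$\xi=\xi^0+\kappa t\,\Pi+C_2\log t+\delta T.$$

For large $T$, (9) holds with $q=C_1/t$, where $C_1$ does not depend on $C_2$. By (15), $\mathcal E\xi\ge(C_2-C)/t\ge Kq$ if $C_2$ is large. So $v=U-q\chi(U)$ is a subsolution, and $v\le1-q$.

It vanishes at time $T$. Near the lateral boundary of $\mathcal O$ it vanishes unless $\xi^0\le-\kappa t$. There $u\ge1-t^{-2}$, by Theorem 1 and Lemma 4(d). Hence $u\ge v$ in $\mathcal O$.

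Together with Theorem 1, this gives $|u-1|\le\delta_0$ for $-2\delta t\le\xi^0\le-C\log t$ and $\omega\in\Omega_0$. Lemma 4(d), with radius a large multiple of $\log t$, yields (16).

### Step 2. Barriers with integrable error

Let $R$ be large and $T\ge R^2$. Let $\psi_0\in C^\infty(\mathbb R^{N-1})$ satisfy $|\nabla^j\psi_0|\le C_j(T/R)^j$ for all $j\ge0$. Extend $\hat B$ and $\hat H$ from $\Omega_1$ to $\mathbb R^{N-1}$, with all derivatives bounded and with $\hat B$ uniformly elliptic. Solve

$$\psi_\tau=\hat B:\nabla_\omega^2\psi-\tfrac12\hat H(\nabla_\omega\psi,\nabla_\omega\psi),\qquad\psi(\cdot,0)=\psi_0.\tag{17}$$

This equation is uniformly parabolic with quadratic growth in the gradient. It has a smooth solution with $|\psi|\le\sup|\psi_0|$, and bounded solutions obey local derivative estimates, both in the interior and up to the initial time [LSU, Chs. IV–V]. Apply these after parabolic rescaling by the length $(\tau+R^2/T^2)^{1/2}$. They give

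$$|\nabla_\omega^j\psi|\le C_j'\,(\tau+R^2/T^2)^{-j/2},\qquad0\le\tau\le1/T.$$

Put $\theta=R^2+t-T\le t$. For small $\varepsilon\ge0$, set

$$q=\varepsilon e^{-\mu(t-T)}+C_*\theta^{-5/4},\qquad k'=(K+1)q,\quad k(T)\ge0,$$

$$\xi^\pm=\xi^1+\psi\Big(\omega,\frac1T-\frac1t\Big)\mp\big(t^{1/4}\Pi(\omega)+k(t)\big).$$

Let $\varphi=\xi^\pm-\xi^0$. With $\tau=1/T-1/t$ we have $t^2(\tau+R^2/T^2)\ge\theta$. Hence

$$|\nabla_y^j\varphi|\le C\theta^{-j/2}\qquad(1\le j\le4),$$

$$\nabla_y\varphi=t^{-1}\nabla_\omega\psi+O(t^{-3/4}),\qquad\nabla_y^2\varphi=t^{-2}\nabla^2_\omega\psi+O(t^{-7/4}).$$

Also

$$\dot\varphi=\beta/t+t^{-2}\psi_\tau\mp\big(\tfrac14t^{-3/4}\Pi+k'\big).$$

By (15), the sum in (9) is $O(\theta^{-3/2})$. Using (17), we get

$$\begin{aligned}\mathcal E\xi^\pm&=\dot\varphi+\tfrac12\hat H(\nabla_y\varphi,\nabla_y\varphi)-\frac\beta t-\hat B:\nabla_y^2\varphi+O(\theta^{-3/2})\\&=\mp\big(\tfrac14t^{-3/4}\Pi+k'\big)+O(\theta^{-5/4}).\end{aligned}$$

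The implied constants depend on the $C_j$ and on $\Pi$, but not on $R,T,\varepsilon,k$. Fix $C_*\ge1$ larger than these constants. For $\varepsilon$ small and $R$ large, Proposition 6 then provides a supersolution $v^+$ and a subsolution $v^-$:

$$v^\pm=U[\xi^\pm]\pm q\chi(U[\xi^\pm]).$$

For large $T$, they are correctly ordered with $u$ near the lateral boundary of $\mathcal O$. Indeed, at a point there with $v^->0$, we have $\xi^0\le-t^{1/4}/2$, so $v^-\le1-q\le u$ by (16). At a point there with $u>0$, we have $\xi^+\le-t^{1/4}/2$ by (16), so $v^+\ge1+q/2\ge u$ by Lemma 4(a). Therefore

$$v^-\le u\le v^+\ \text{ at time }T\quad\Longrightarrow\quad v^-\le u\le v^+\ \text{ in }\mathcal O.\tag{18}$$

Moreover, for all $t\ge T$,

$$k(t)\le k(T)+C(\varepsilon+R^{-1/2}).\tag{19}$$

### Step 3. Location up to $O(1)$

Take $\psi_0=0$ and $\varepsilon=0$, and fix $R$ and $T$. The initial ordering in (18) holds if $k(T)$ is large enough. We conclude that

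$$u=0\ \text{ for }\xi^1\ge C,\qquad u\to1\ \text{ uniformly as }\xi^1\to-\infty,\ t\to\infty.\tag{20}$$

In particular, the front position

$$S(\omega,t)=\sup\{\xi^1(t\omega,x_N,t):\ u(t\omega,x_N,t)>0\}$$

is bounded. It is lower semicontinuous in $\omega$, hence measurable.

### Step 4. The front is locally planar

We claim that, as $t\to\infty$ and for each fixed $R$,

$$u-\Phi_p(\xi^1-S)\to0,\qquad\sup_{|\omega'-\omega|\le R/t}|S(\omega',t)-S(\omega,t)|\to0,\tag{21}$$

uniformly for $\omega$ in compact subsets of $\Omega$.

Take $t_j\to\infty$ and $\omega_j\to\omega\in\Omega$. Let $x_j$ be the point above $t_j\omega_j$ with $\xi^1(x_j,t_j)=0$. Then $\xi^1(x_j+x,t_j+t)\to x\cdot p-c(p)t$ locally uniformly. By (20) and Proposition 7, a subsequence of $u_j=u(x_j+\cdot,t_j+\cdot)$ converges locally uniformly to $\Phi_p(x\cdot p-c(p)t-s_0)$.

The supports converge as well. Let $\mathcal B$ be a closed ball in $\{x\cdot p>s_0\}$. Since $c(p)>0$, (20) gives $\tau>0$ such that $u_j(\cdot,-\tau)=0$ on $\mathcal B$ for large $j$. Also $u_j\to0$ uniformly on $\mathcal B\times[-\tau,0]$. By Lemma 4(b), $u_j(\cdot,0)$ vanishes on the concentric ball of half the radius for large $j$.

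Together with (20), this gives $S(\omega_j+y/t_j,t_j)\to s_0$, locally uniformly in $y$. The sequences were arbitrary, and (20) controls large values of $|\xi^1|$. So (21) follows.

### Step 5. Convergence of the shift

Fix a small $\varepsilon>0$. Restrict $-S(\cdot,T)$ to a compact neighbourhood of $\overline\Omega_1$ in $\Omega$, extend it by zero, and mollify at scale $R/T$. Call the result $\psi_0$. By Step 3, it satisfies the bounds of Step 2 with $C_j$ independent of $R$ and $T$. Take $k(T)=\varepsilon$.

We check the initial ordering in (18). Put $\hat\xi=\xi^1+\psi_0$ at time $T$, so that $\xi^+\le\hat\xi-\varepsilon$ and $\xi^-\ge\hat\xi+\varepsilon$. Let $o(1)$ denote quantities that are uniformly small when first $R$ and then $T$ are large. By (21),

$$u=\Phi_p(\hat\xi)+o(1),\qquad u=0\ \text{ for }\hat\xi\ge\varepsilon/2.$$

By Proposition 6(i),

$$v^+\ge(\mathrm{id}+\varepsilon\chi)\big(\Phi_p(\hat\xi-\varepsilon)\big)-o(1),\qquad v^-\le(\mathrm{id}-\varepsilon\chi)\big(\Phi_p(\hat\xi+\varepsilon)\big)+o(1),$$

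and $v^-=0$ for $\hat\xi\ge-\varepsilon$.

On $\{\hat\xi\le\varepsilon/2\}$, the main term in the bound for $v^+$ exceeds $\Phi_p(\hat\xi)$ by a positive constant depending on $\varepsilon$. On $\{\hat\xi\le-\varepsilon\}$, the main term in the bound for $v^-$ lies below $\Phi_p(\hat\xi)$ by such a constant. Hence $v^-\le u\le v^+$ at time $T$, for suitable $R\ge\varepsilon^{-2}$ and $T$.

The positivity set of $v^\pm$ is exactly $\{\xi^\pm<0\}$. So (18) and (19) give, over $\Omega_0$ and for all $t\ge T$,

$$u>0\ \text{ if }\xi^1+\psi<-C\varepsilon,\qquad u=0\ \text{ if }\xi^1+\psi\ge C\varepsilon.\tag{22}$$

As $t\to\infty$, the function $\psi(\cdot,\frac1T-\frac1t)$ converges uniformly to the continuous function $\psi(\cdot,\frac1T)$. Therefore

$$\limsup_{t\to\infty}\ \sup_{\Omega_0}|S(\cdot,t)+\psi(\cdot,1/T)|\le C\varepsilon,$$

with $C$ independent of $\varepsilon$. It follows that $S(\cdot,t)$ is uniformly Cauchy. Its limit $S_\infty$ is a uniform limit of continuous functions, so it is continuous.

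By (21), $u-\Phi_p(\xi^1-S_\infty)\to0$ uniformly. By (22), for each $\varepsilon>0$ and large $t$, $u$ is positive where $\xi^1-S_\infty\le-\varepsilon$ and zero where $\xi^1-S_\infty\ge\varepsilon$.

### Step 6. Return to normal coordinates

Let $n=n(x,t)$ be close to $e_N$. The Lagrange condition and homogeneity give $x=t\nabla c(n)+d\,n$. Fix $\delta'>0$ small and $C$ large. In three ranges the assertion of Theorem 2 is already known:

- for $d\le-\delta't$, by Theorem 1;
- for $-\delta't\le d\le-C\log t$, by (16), since then $-\delta t\le\xi^0\le d$;
- for $d\ge C$, by (13).

In the remaining range, let $\omega_n$ be defined by $p(\omega_n)=n/n_N$. Then $\omega=\omega_n+O(t^{-1}\log t)$, and Taylor expansion gives

$$\xi^1=|p(\omega_n)|\,\big(d+\beta(n)\log t\big)+o(1).$$

Step 5 now gives the theorem, with $s(n)=S_\infty(\omega_n)/|p(\omega_n)|$. The conclusion determines $s(n)$ uniquely, so these local definitions agree on overlaps. ∎

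## 8. Proof of Corollary 3

If $f=0$, then $\Sigma=S^{N-1}$, $d=|x|-c_*t$ and $n=x/|x|$. For $v\perp p$ we have $\partial_vz=0$. So (3) gives $\beta=(N-1)\langle D\rangle/c_*$ on the unit sphere, and the convergence follows from Theorem 2.

For the Lipschitz bound we use Jones's reflection argument [J]. If $|x'|^2-|x|^2\ge2R|x'-x|$, the bisecting hyperplane of $x$ and $x'$ separates $x'$ from $B_R$. Comparing the positive classical approximations with their reflections gives $u(x',t)\le u(x,t)$. Take

$$x=(c_*t-\beta\log t+s(n)+\varepsilon)n,\qquad x'=(c_*t-\beta\log t+s(n')-\varepsilon)n'.$$

For large $t$ we have $u(x,t)=0<u(x',t)$, so $|x'|^2-|x|^2<2R|x'-x|$. Divide by $2c_*t$, let $t\to\infty$, and then let $\varepsilon\to0$. This gives $s(n')-s(n)\le R|n'-n|$.

For the last assertion we use two distant bumps, as Rossi [R] does for linear diffusion. Let $v$ be an invading solution with datum $\ell\,1_{B_{R_0}}$, where $a<\ell<1$. Its shift $s_v$ is constant. Let $u_0$ equal $\ell$ on the two balls $B_{R_0}(\pm\lambda e_1)$ and $0$ elsewhere. By comparison, $s(\pm e_1)\ge s_v+\lambda$.

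At time $t_0=\lambda^2$, we have $v\ge\ell$ on the ball of radius $\varrho=c_*t_0-\beta\log t_0-C$. For a constant $C'$ independent of large $\lambda$, each of the balls $B_\varrho(\mp(\varrho-C')e_2)$ contains $\operatorname{supp}u_0$. Hence

$$u(x,t)\le v\big(x\pm(\varrho-C')e_2,\ t+t_0\big),$$

and therefore

$$s(\pm e_2)\le s_v+c_*t_0-\varrho+C'=O(\log\lambda).$$

For large $\lambda$, the difference between the widths of the support in the directions $e_1$ and $e_2$ thus tends to a positive limit. So the free boundary approaches no family of spheres. ∎
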